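# The running time of cutting-plane methods: a deterministic cubic algorithm and an equivalence with online matrix–vector multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jiang, Lee, Song and Wong (2020) solved convex feasibility with a separation oracle in randomized time $O(n^3\log\kappa)$ and conjectured that this is optimal. We prove their conjecture up to a factor $n^{o(1)}$, assuming the Online Matrix–Vector (OMv) conjecture. For polynomial $\kappa$ we prove an unconditional equivalence: feasibility has a truly subcubic algorithm if and only if OMv over the integers has one. We also give a deterministic cutting-plane method that makes the optimal number of oracle calls and uses $O(n^2)$ operations per step, without fast matrix multiplication.

## 1. Introduction

In the **feasibility problem**, an unknown convex set $K\subseteq[-R,R]^n$ contains a Euclidean ball of radius $r$, and we must find a point of $K$. Given $x$, a separation oracle either reports that $x\in K$ or returns $c\ne0$ with $c^\top(x'-x)\ge0$ for all $x'\in K$.

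The set $K$ is fixed in advance. The oracle may give any valid answer, possibly depending on earlier queries, but it does not see the algorithm's coins. Its own work is not counted. We assume that $n\ge2$ and that $R,r$ are powers of two, and we put $\kappa=nR/r$.

### Previous results

| Method | Oracle calls | Other operations | Deterministic |
|---|---|---|---|
| Ellipsoid method (see [5]) | $n^2\log\kappa$ | $n^4\log\kappa$ | yes |
| Vaidya [4] | $n\log\kappa$ | $n^{\omega+1}\log\kappa$ | yes |
| Lee–Sidford–Wong [3] | $n\log\kappa$ | $n^3\log^{O(1)}\kappa$ | no |
| Jiang–Lee–Song–Wong [2] | $n\log\kappa$ | $n^3\log\kappa$ | no |
| **Theorem 1** | $n\log(2R/r)$ | $n^3\log(2R/r)$ | **yes** |

Here $\omega$ is the matrix multiplication exponent. Even with the recently announced bound $\omega\le9/4$ [9], Vaidya's exponent is $3.25$. The method of [2] uses both random sketching and fast rectangular matrix multiplication. The same gap between deterministic $n^{\omega+1}$ and randomized $n^3$ appears in the recent cutting-plane algorithm of Ene and Nguyen [8].

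In [2] it is conjectured that

> "Solving the feasibility problem requires $\Omega(n^3\log\kappa)$ time."

The evidence given there is the hardness of certain matrix-maintenance subroutines, which does not constrain algorithms that avoid them. To my knowledge, the best lower bound on time for the problem itself came from the query bound $\Omega(n\log(R/r))$ [5]. That bound is only quadratic in $n$.

### New results

We measure *time* on a word RAM with $O(\log n)$-bit words, for $\log\kappa\le n^{O(1)}$. Queries are written out as vectors of $\Theta(\log\kappa)$-bit fixed-point numbers. Answers have at most $C\log\kappa$ bits per entry, where $C$ is a sufficiently large absolute constant. Randomized algorithms must succeed with probability at least $2/3$.

In **integer OMv**, we are given $M\in\{0,1\}^{N\times N}$ and then $N$ vectors $v_t\in\{0,1\}^N$. We must output $Mv_t\in\mathbb Z^N$ before seeing $v_{t+1}$. The **OMv conjecture** [6] says that, for every $\delta>0$, even the Boolean products cannot be computed this way in randomized time $O(N^{3-\delta})$. Some "hinted" variants were recently refuted [10]. To my knowledge the conjecture itself remains open (see [11]).

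**Theorem 1.** *A deterministic algorithm solves the feasibility problem in $O(n\log(2R/r))$ steps. Each step uses at most one oracle call and $O(n^2)$ arithmetic operations, including at most one square root. In the word-RAM setting, numbers with $O(\log\kappa)$ bits suffice.*

**Theorem 2.** *Let $0<\delta<1$. Let $L=L(n)$ be an integer, computable in time $O(n)$, with $7\log_2n\le L\le n^{1-\delta}$ for large $n$. Suppose a randomized algorithm solves feasibility with $R/r=2^L$ in time $O(n^{3-\delta}L)$, using any number of oracle calls. Then integer OMv can be solved in randomized time $O(N^{3-\delta/60})$, and the OMv conjecture is false.*

For larger $L$, writing down $\Omega(nL)$ queries already takes $\Omega(n^{3-\delta}L)$ bits.

**Theorem 3.** *If integer OMv can be solved in randomized time $O(N^{3-\delta})$, where $0<\delta\le1$, then feasibility can be solved with $O(n\log(2R/r))$ oracle calls in randomized time $n^{3-\delta/2}\log^{O(1)}\kappa$.*

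**Corollary.** *Fix $c\ge7$ and let $R/r=2^{\lceil c\log_2n\rceil}$. Feasibility has a truly subcubic randomized algorithm if and only if integer OMv has one. Under the OMv conjecture, its deterministic and randomized time exponents both equal $3$.*

### Ideas and related work

The algorithm has a feature in common with Ghanbari and Scheinberg's accelerated proximal quasi-Newton method [1]. They pair each change of the metric with a change of a compensating scalar, so that one potential function stays monotone. Their rate follows as long as the scalar stays away from zero. They also show that a single scalar can collapse geometrically when the metric changes shape.

We give each rank-one piece of the metric its own compensating scalar, and we add a barrier that keeps these scalars away from zero. Every change of the metric then gains a constant amount of potential, which pays for its $O(n^2)$ cost.

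Several ingredients have the following sources.

- Adding and dropping constraints by leverage score is due to Vaidya [4]. The regularization is similar to that of [3].
- Lazy rank-one updates go back to Karmarkar [12], and [13] charges them to a potential.
- The lower bound uses Freivalds' test [14], block splitting from [6], and iterative refinement. Refinement was used for OMv-hardness of dynamic regression in [7].
- The lower bound also uses the principle that a uniform sample captures the heavy directions of a set of vectors [15].

All proofs are self-contained. Unmarked norms are Euclidean or spectral.

## 2. The algorithm in exact arithmetic

Rescale so that $R=1$. Fix
$$\varepsilon=10^{-13},\qquad \tau=1000\,\varepsilon,\qquad c_0=10^{-5}\varepsilon .$$
These constants are not optimized.

### 2.1 State and potential

A state consists of $m\le n/\varepsilon$ inequalities $a_i^\top x\ge b_i$, each valid on $K$, together with multipliers $y_i>0$. Let $A$ have rows $a_i^\top$, and define
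$$H=I+A^\top A,\qquad \sigma_i=a_i^\top H^{-1}a_i,\qquad w_i=\sigma_i+\varepsilon,\qquad \rho_i=w_i/y_i,\qquad z=A^\top y .$$
The scores satisfy $0\le\sigma_i<1$ and $\sum_i\sigma_i=n-\operatorname{tr}H^{-1}\le n$.

Put $\phi(w,y)=(w-y)^2/y$ and $\Phi=\sum_i\phi(w_i,y_i)$. The potential is
$$\Psi=\ln\det H+b^\top y-\tfrac12\|z\|^2-\tfrac14\Phi-120\,\varepsilon m .$$
We start with $m=0$, so that $\Psi=0$. We also define
$$g_i=b_i+\tfrac14(\rho_i^2-1),\qquad x=H^{-1}(A^\top g+z),\qquad p=g-Ax,\qquad \nu^2=\|p\|^2+\|A^\top p\|^2 .$$
Since $A^\top A=H-I$,
$$A^\top p=x-z. \tag{1}$$

### 2.2 Moves

Call a state *balanced* if $1/16\le\rho_i\le16$ for all $i$. Each step performs one allowed move from the following list. All formulas refer to the state before the move.

1. **Shrink $i$**, allowed if $\rho_i\ge15$ and $\rho_i\ge\max_j\rho_j-1$. Divide $(a_i,b_i)$ by $1.01$ and multiply $y_i$ by $1.01$.

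2. **Stretch $i$**, allowed if $\rho_i\le1/15$. Double $(a_i,b_i)$ and halve $y_i$.

3. **Center**, allowed if the state is balanced and $\nu\ge1$. Add $10^{-4}\varepsilon\,p/\nu$ to $y$.

4. **Cut**, allowed if the state is balanced and $m<n/\varepsilon$. Query $x$, and stop if $x\in K$. Otherwise let $a$ be the positive multiple of the answer with $a^\top H^{-1}a=\tau$. Put $h=H^{-1}a$ and $\bar y=\varepsilon+\tau/(1+\tau)$. Replace $y$ by $y-\bar yAh$, and append the row $(a,a^\top x)$ with multiplier $\bar y$.

5. **Drop $i$**, allowed if the state is balanced, $\nu\le2$ and $\sigma_i\le2\varepsilon$. Put $h=H^{-1}a_i$ and $\bar y=y_i/(1-\sigma_i)$. Add $\bar y\,a_j^\top h$ to $y_j$ for each $j\ne i$, and delete row $i$.

An allowed move always exists. It can be found even if $\rho_i$, $\sigma_i$ and $\nu^2$ are known only to within $\varepsilon/2$:

- If the largest computed $\rho_i$ exceeds $15.5$, shrink that row.
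- Otherwise, if the smallest is below $1/15.5$, stretch that row.
- Otherwise the state is balanced. If $m<n/\varepsilon$, cut.
- Otherwise, if the computed $\nu^2$ exceeds $2$, center.
- Otherwise drop the row with the smallest computed score. This is allowed because $\min_i\sigma_i\le n/m=\varepsilon$.

### 2.3 Every move gains

For a vector $a$, put $h=H^{-1}a$ and $t=a^\top h$. The definition of $H$ and the Cauchy–Schwarz inequality give
$$\|Ah\|^2+\|h\|^2=t,\qquad (a_j^\top h)^2\le t\sigma_j. \tag{2}$$
In particular, for $a=a_i$ we have $\sum_{j\ne i}(a_j^\top h)^2\le\sigma_i(1-\sigma_i)$.

Let $H'=H+s\,aa^\top\succ0$, and let $\Delta_j$ be the change in the score of an unchanged row $j$. The rank-one update formulas are
$$\frac{\det H'}{\det H}=1+st,\qquad H'^{-1}=H^{-1}-\frac{s\,hh^\top}{1+st},\qquad \Delta_j=-\frac{s\,(a_j^\top h)^2}{1+st}. \tag{3}$$

Finally, with $\rho=w/y$, direct expansion gives
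$$\phi(w+\Delta,y+e)-\phi(w,y)=2(\rho-1)\Delta-(\rho^2-1)e+\frac{(\Delta-\rho e)^2}{y+e}. \tag{4}$$

**Lemma 4.** *Every allowed move that does not stop the algorithm increases $\Psi$ by at least $c_0$. Every multiplier that the move creates or decreases is at least $\varepsilon/25$ afterwards.*

*Proof.* Shrink and Stretch preserve $z$, $b^\top y$ and $m$. For these two moves, only $\ln\det H-\Phi/4$ changes.

**Stretch.** Write $\Phi=\sum w_j^2/y_j-2\sum w_j+\sum y_j$. The matrix $H$ increases. Hence $\det H$ and $\sum w_j$ do not decrease, $w_j$ does not increase for $j\ne i$, and $w_i$ at most quadruples. The change in $\Phi$ is therefore at most
$$32\rho_i^2y_i-y_i/2\le-y_i/4 .$$
Both claims follow from $y_i\ge15\varepsilon$.

**Shrink.** Here $H'=H-s\,a_ia_i^\top$ with $s=1-1.01^{-2}\le0.02$. The score of row $i$ changes by $\Delta_i=-D$, where
$$D=\frac{s\sigma_i(1-\sigma_i)}{1-s\sigma_i}\le0.02\,w_i .$$
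By (2) and (3), $\Delta_j\ge0$ for $j\ne i$ and $\sum_{j\ne i}\Delta_j\le D$. Also $|\Delta_j|\le\frac{s}{1-s}w_j=0.0201\,w_j$ for all $j$.

First change $w$ with $y$ fixed. We have $\rho_j\le\rho_i+1$ for all $j$, so by (4) the change in $\Phi$ is
$$2\sum_j(\rho_j-1)\Delta_j+\sum_j\frac{\rho_j\Delta_j^2}{w_j}\le2D+0.0201(\rho_i+1)\cdot2D\le(0.04+0.001\rho_i)\,w_i .$$
Next multiply $y_i$ by $1.01$. Since $w_i'\ge0.98w_i$, this changes $\Phi$ by
$$-\frac{w_i'^2}{101\,y_i}+\frac{y_i}{100}\le(0.001-0.0095\rho_i)\,w_i .$$
As $\rho_i\ge15$, the two changes together lower $\Phi$ by at least $0.086w_i$. By concavity, $\ln(1-s\sigma_i)\ge\sigma_i\ln(1-s)\ge-0.02w_i$. So $\Psi$ rises by at least $0.001w_i\ge c_0$. No multiplier decreases.

**A common estimate for the other three moves.** Keep $x$ at its value before the move, and write
$$\Psi=\ln\det H-120\,\varepsilon m+\Big[x^\top z-\tfrac12\|z\|^2\Big]+\sum_j\psi_j,\qquad \psi_j=y_j(b_j-a_j^\top x)-\tfrac14\phi(w_j,y_j).$$
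Let $J$ be the set of rows present both before and after the move. Let $\Delta_j$, $e_j$ and $f$ be the changes in $w_j$, $y_j$ and $z$. Put
$$\mu^2=\sum_{j\in J}e_j^2+\|f\|^2,\qquad \Lambda=\sum_{j\in J}p_je_j+p^\top Af .$$
In each case we will check that $\mu\le\varepsilon/50$. Balance gives $y_j\ge\varepsilon/16$, so then $y_j+e_j\ge\max(y_j/2,\varepsilon/25)$. A new multiplier is at least $\varepsilon$, so the second claim of the lemma follows.

By (1), the bracket changes by $p^\top Af-\frac12\|f\|^2$. Moreover,
$$\frac{(\Delta_j-\rho_je_j)^2}{4(y_j+e_j)}\le\frac{\rho_j\Delta_j^2+\rho_j^3e_j^2}{w_j}.$$
By (4), the bracket and $\sum_{j\in J}\psi_j$ therefore change in total by at least
$$\Lambda-\frac12\sum_{j\in J}(\rho_j-1)\Delta_j-16\sum_{j\in J}\frac{\Delta_j^2}{w_j}-\frac{4096\,\mu^2}{\varepsilon}. \tag{5}$$

**Center.** Here $\Delta=0$, $f=A^\top e$, $\mu=10^{-4}\varepsilon$ and $\Lambda=\mu\nu\ge\mu$. The gain is at least $\mu-0.41\mu\ge c_0$.

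**Cut.** Here $e=-\bar yAh$ and $f=\bar y(a-A^\top Ah)=\bar yh$. Hence $\Lambda=0$, and by (2),
$$\mu=\bar y\sqrt\tau\le2\tau^{3/2}=\varepsilon/50 .$$
The new row has score $\tau/(1+\tau)$ and passes through $x$, so its $\psi$ is zero. By (2) and (3), $-\tau w_j\le\Delta_j\le0$ and $\sum_J|\Delta_j|\le\tau$. Using $\rho_j>0$ in (5), the gain is at least
$$\ln(1+\tau)-120\,\varepsilon-\tau/2-16\tau^2-2\varepsilon\ge300\,\varepsilon .$$

**Drop.** Here $w_i\le3\varepsilon$, $y_i\le48\varepsilon$ and $\bar y\le49\varepsilon$. We have
$$f=-y_ia_i+\bar y\,(A^\top Ah-\sigma_ia_i)=-\bar yh .$$
Hence $\Lambda=-\bar y\sigma_ip_i$ and $\mu^2\le\bar y^2\sigma_i\le4802\,\varepsilon^3\le(\varepsilon/50)^2$.

The deleted term is $\psi_i=y_ip_i-\frac12w_i(\rho_i-1)$. Since $|p_i|\le\nu\le2$,
$$\Lambda-\psi_i=-\bar yp_i+\tfrac12w_i(\rho_i-1)\ge-99.5\,\varepsilon .$$
By (2) and (3), $0\le\Delta_j\le3\varepsilon w_j$ and $\sum_J\Delta_j\le2\varepsilon$. So the second term of (5) is at least $-15\varepsilon$, and the last two terms total at least $-2\cdot10^7\varepsilon^2\ge-\varepsilon/2$. Finally, $\ln(1-\sigma_i)\ge-3\varepsilon$. The gain is at least $(120-99.5-15-0.5-3)\varepsilon=2\varepsilon$. ∎

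### 2.4 The potential is bounded

**Lemma 5.** *Suppose $K$ contains the ball of radius $r$ about $x^*$, and $y_i\ge\varepsilon/32$ for all $i$. Put $s_i=a_i^\top x^*-b_i$ and $S=\sum_is_i$. Then $s_i\ge r\|a_i\|$, and*
$$\Psi+\frac{\varepsilon S}{64}+\frac\Phi4\le U:=\frac n2+2n\ln\frac{128}{\varepsilon r}.$$

*Proof.* Each inequality is valid on the ball, which gives $s_i\ge r\|a_i\|$. Next,
$$b^\top y-\tfrac12\|z\|^2=z^\top x^*-\tfrac12\|z\|^2-\sum_iy_is_i\le\frac n2-\frac{\varepsilon S}{32}.$$
By the triangle inequality for the nuclear norm, the singular values of $A$ sum to at most $\sum_i\|a_i\|\le S/r$. Using $1+\lambda^2\le(1+\lambda)^2$ for $\lambda\ge0$, and then concavity of the logarithm,
$$\ln\det H\le2n\ln\Big(1+\frac S{nr}\Big)\le2n\ln\Big[\frac{128}{\varepsilon r}\Big(1+\frac{\varepsilon S}{128n}\Big)\Big]\le2n\ln\frac{128}{\varepsilon r}+\frac{\varepsilon S}{64}.$$
Adding the two estimates proves the lemma. ∎

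By Lemmas 4 and 5, the algorithm stops within $U/c_0+1=O(n\log(2/r))$ steps. We maintain $H^{-1}$ and the scores by (3). A step then consists of $O(1)$ matrix–vector products, $O(1)$ rank-one updates and $O(n)$ other operations. This proves Theorem 1 in exact arithmetic.

## 3. Finite precision

Let the working precision $\zeta$ be a power of two, to be chosen last. The symbol $\Gamma$ denotes bounds of the form $O(\kappa^{O(1)})$ that do not depend on $\zeta$. Its value may change from line to line.

Store row $i$ as $(a_i,b_i)=\lambda_i(c_i,c_i^\top x_i)$, where $c_i$ is the oracle's answer at the rounded query $x_i$. The pair $(c_i,c_i^\top x_i)$ is kept exactly. The scalars $\lambda_i$ and $y_i$ are rounded up to multiples of $\zeta$. The stored inequalities are therefore exactly valid.

Let $H$, $\sigma$ and $\Psi$ denote the exact values for the stored state. The algorithm keeps a symmetric approximation $B$ to $H^{-1}$, initially $I$, and approximate scores $\tilde\sigma$. As in [16], we track the backward error of $B$. We show by induction that after $t$ steps:

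- **(i)** $\Psi\ge tc_0/2$, and $y_i\ge\varepsilon/32$ for all $i$;
- **(ii)** $\|B^{-1}-H\|\le t\,\Gamma_1\zeta$;
- **(iii)** $\|\tilde\sigma-\sigma\|_\infty\le t\,\Gamma_2\zeta$.

By (i) and Lemma 5, the quantities $t$, $S$ and $\Phi$ are at most $\Gamma$. So are $\|a_i\|\le S/r$, $|b_i|\le S+\sqrt n\|a_i\|$ and $y_i\le\Phi+2w_i$. Thus $I\preceq H\preceq\Gamma I$. Every answer satisfies $1/\Gamma\le\|c\|\le\Gamma$, so also $\lambda_i\le\Gamma$.

**Preserving (i).** A move is computed by a constant number of vector and matrix–vector operations on data bounded by $\Gamma$. Every denominator and every argument of a square root is at least $1/\Gamma$. The variable ones are $y_i$, $\nu$ and $\nu^2$ in Center, $1-\sigma_i$ in Drop, and $c^\top H^{-1}c$ in Cut.

By (ii) and (iii), all computed quantities therefore have error at most $\Gamma\zeta$. The rule of Section 2.2 selects an allowed move, and the new state is within $\Gamma\zeta$ of the exact result of that move. By Lemma 4, the multipliers remain at least $\varepsilon/32$. On the segment between the exact and computed results, the gradient of $\Psi$ in $(A,b,y)$ is at most $\Gamma$, because $H\succeq I$ and $y_i\ge\varepsilon/32$. So the gain is at least $c_0-\Gamma\zeta\ge c_0/2$.

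**Preserving (ii).** The actual change in $H$ is $s\,cc^\top$ for an exactly known scalar $s$. Round $Bc$ and $-s/(1+s\,c^\top Bc)$ to multiples of $\zeta$, obtaining $v$ and $\theta$. Set $B'=B+\theta vv^\top$ exactly.

Both $B^{-1}$ and $B^{-1}+s\,cc^\top$ lie between $I/2$ and $\Gamma I$. In particular, the denominator above is at least $1/\Gamma$. By (3), $B'$ is within $\Gamma\zeta$ of $(B^{-1}+s\,cc^\top)^{-1}$. Inverting gives
$$\|B'^{-1}-(B^{-1}+s\,cc^\top)\|\le\Gamma_1\zeta ,$$
where $\Gamma_1$ depends only on the magnitude bounds. So the backward error grows additively.

**Preserving (iii).** For an unchanged row, add the rounded value of $\theta(a_j^\top v)^2$ to $\tilde\sigma_j$. Before rounding, this equals $a_j^\top(B'-B)a_j$. By (ii), it is within $\Gamma_2\zeta$ of the true change, where $\Gamma_2$ depends only on $\Gamma_1$ and the magnitude bounds. For a new or rescaled row, recompute the score from $B'$.

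Taking $1/\zeta$ to be a sufficiently large polynomial in $\kappa$ closes the induction. The entries of $B$ are multiples of $\zeta^3$, and all numbers have $O(\log\kappa)$ bits. This completes the proof of Theorem 1. ∎

## 4. Proof of Theorem 3

The algorithm of Section 3 uses two matrices: $B$, and the matrix of answers $c_i$, padded with zero rows to size $(n/\varepsilon)\times n$. Each step performs $O(1)$ exact products of these matrices or their transposes with vectors, $O(1)$ exact rank-one updates, and $O(n)$ other operations. Below we suppress factors $\log^{O(1)}\kappa$.

Let $d=\lceil\sqrt n\rceil$. By splitting numbers into signs and bits, the assumed OMv algorithm multiplies a $d\times d$ fixed-point matrix by $O(d)$ online fixed-point vectors in time $O(d^{3-\delta})$.

Work in phases of $d$ steps. During a phase, represent each matrix as $X_0+VW^\top$, where $V$ and $W$ have $O(d)$ columns. The costs per phase are as follows.

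- Products with $VW^\top$ cost $O(nd^2)$.
- Products with $X_0$ cost $O(n^2d^{1-\delta})$, by splitting $X_0$ into $O(n^2/d^2)$ blocks of size $d\times d$.
- Forming $X_0+VW^\top$ at the end takes $O(n^2/d^2)$ products of $d\times d$ matrices. The OMv algorithm computes these in time $O(n^2d^{1-\delta})$.

The amortized cost per step is $O(nd+n^2d^{-\delta})=O(n^{2-\delta/2})$.

Majority voting reduces the error probability of each OMv instance to an arbitrarily small inverse polynomial in $\kappa$. For a fixed oracle strategy, the error-free run is deterministic, so all its OMv inputs are fixed sequences. A union bound shows that the randomized implementation reproduces this run with probability at least $2/3$. ∎

## 5. Proof of Theorem 2

We hide $K$ at the end of a random walk on the graph $\{(Z,MZ)\}$ of the matrix $M$. The steps of the walk encode the online vectors. A query far from the walk's current position can be cut off without revealing any future step. A query far from the graph can be cut off by a cheap random test. The feasibility algorithm is therefore forced to follow the walk, and in doing so it computes products with $M$.

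Notation in this section is independent of Sections 2–4. Let $\mathcal A$ be the assumed algorithm, and treat its output as a final query. Let $d$ be a large power of two, and let $q$ be the largest power of two with $q\le d^{\delta/15}$. Put
$$k=q^4,\quad n=2dk,\quad L=L(n),\quad E=\lceil L/7\rceil,\quad T=dE,\quad R=d^2,\quad r=d^22^{-L}.$$
Then $n\le d^2$ and $T\le d^3$. From $L\ge7\log_2n\ge7\log_2d+7$ we get
$$r\le\tfrac14\,d^{-4}\,2^{-E}. \tag{6}$$
We write $\tilde O$ to hide powers of $\log d$. Each query has $\Omega(nL)$ bits, so $\mathcal A$ makes at most $Q=\tilde O(n^{2-\delta})\le d^4$ queries.

### 5.1 A weak multiplier

**Proposition 6.** *There is a randomized procedure that, given $M\in\{0,1\}^{d\times d}$, builds a read-only table in time $O(d^7)$. It then receives online vectors $w_1,\dots,w_T\in d^{-3}\mathbb Z^d$ of norm at most $1$, chosen independently of its randomness. For each $w_t$ it either quits or outputs $\hat z_t,\hat y_t\in d^{-3}\mathbb Z^d$. It has the following properties.*

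1. *Its online running time is $\tilde O(Td^2/q^2)$.*
2. *With probability $1-2^{-\Omega(q)}$, all its outputs satisfy*
$$\|\hat z_t-w_t\|\le\tfrac12,\qquad\|\hat y_t-M\hat z_t\|_\infty\le\tfrac1{8d}. \tag{7}$$
3. *The probability that it ever quits is at most $1/2$.*

**The procedure.** The table holds $q(Q+T)$ pairs $(f,M^\top f)$ with independent uniform $f\in\{\pm1\}^d$. Identify $\mathbb R^n$ with the space of pairs $(Z,Y)$ of $d\times k$ matrices, and start one run of $\mathcal A$.

Divide the $T$ rounds into $E$ epochs of $d$ rounds each. Put $h_t=2^{-\lceil t/d\rceil}$ and $C_0=Z_0=Y_0=0$. Maintain a list of pairs $(u,Mu)$, emptied at the start of each epoch, and let $G=\sum uu^\top$, summed over the list. The vectors $Gw$ and $MGw$ can be computed from the list with $O(d)$ operations per entry.

Round $t$ has three parts.

**Move.** Let $u_t$ be $(I-G)w_t$ with each coordinate rounded toward zero to a multiple of $d^{-4}$. The rounding error has norm at most $d^{-3}$. Draw a bit $\xi_t$ with $\Pr[\xi_t=1]=q^{-2}$, and draw a uniform $\theta_t\in\{\pm q^{-2}\}^k$.

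- If $\xi_t=1$, compute $Mu_t$ directly, append $(u_t,Mu_t)$ to the list, and set $C_t=C_{t-1}$.
- If $\xi_t=0$, set $C_t=C_{t-1}+h_tu_t\theta_t^\top$.

**Chase.** Take the pending query $x$ of $\mathcal A$, running $\mathcal A$ to its next query if none is pending. Round $x$ coordinatewise to multiples of $r$, obtaining $\tilde x=(Z,Y)$. Apply the first applicable rule below, and repeat until rule (d) applies.

- **(a)** If $x\notin[-R,R]^n$, answer with a violated facet of this cube.
- **(b)** If $\|Z-C_t\|_F>h_t/8$, answer with the vector $(C_t-Z,\,0)$.
- **(c)** Take $q$ unused vectors $f$ from the table. For each of them and each $j\le k$, evaluate the linear functional $\ell(Z,Y)=f^\top(Y-MZ)e_j$. If $|\ell(\tilde x)|>h_t/d^2$ for some such $\ell$, answer with $-\operatorname{sign}(\ell(\tilde x))\nabla\ell$.
- **(d)** Otherwise set $(Z_t,Y_t)=(Z,Y)$ and leave the query pending.

**Output.** If $\xi_t=1$, output $(w_t,Mw_t)$, computed directly. Otherwise output the following vectors, rounded to multiples of $d^{-3}$:
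$$\hat z_t=Gw_t+\frac{(Z_t-Z_{t-1})\theta_t}{h_t},\qquad \hat y_t=MGw_t+\frac{(Y_t-Y_{t-1})\theta_t}{h_t}.$$

The procedure quits if the list exceeds $2d/q^2$ entries. It also quits if it needs another query and $\mathcal A$ has halted or exceeded its time bound.

The Move parts do not depend on $\mathcal A$. For the analysis we define them for all $t\le T$, even if the procedure quits.

### 5.2 The future of the walk is unpredictable

**Lemma 7.** *At all times, $0\preceq G\preceq2I$ and $\|u_t\|\le1$.*

*Proof.* We show by induction that $G\preceq(1+\chi)I$, with $\chi=3jd^{-3}$, after $j\le d$ insertions. This bound implies that $\bar u=(I-G)w_t$ has norm at most $1$, and hence so does $u_t$. Then
$$G+u_tu_t^\top\preceq G+\bar u\bar u^\top+2d^{-3}I\preceq G+(I-G)^2+2d^{-3}I .$$
For $\lambda\in[0,1+\chi]$ we have $\lambda+(1-\lambda)^2\le1+\chi+\chi^2$. Since $\chi^2\le9d^{-4}\le d^{-3}$, the induction goes through. ∎

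**Lemma 8.** *Fix $t$ and condition on $(\xi_s,\theta_s)_{s\le t}$. For every fixed $d\times k$ matrix $W$ with $\|W\|_F=1$,*
$$\Pr\big[\langle W,C_T-C_t\rangle>h_t/16\big]\le e^{3-q/32}.$$

*Proof.* For $s>t$ put
$$X_s=\frac{\langle W,C_s-C_{s-1}\rangle}{h_t},\qquad \beta_s=\Big(\frac{h_s}{h_t}\Big)^2\|W^\top u_s\|^2\in[0,1].$$
The number $\beta_s$ is determined before $\xi_s$ and $\theta_s$ are drawn.

If $\xi_s=1$, then $X_s=0$. If $\xi_s=0$, then $X_s$ is a sum of independent random signs whose squared coefficients total $\beta_s/q^4$. So, conditionally on the past,
$$\mathbb E\,e^{qX_s/2-\xi_s\beta_s}\le q^{-2}e^{-\beta_s}+(1-q^{-2})\,e^{\beta_s/(8q^2)}\le1-\frac{\beta_s}{2q^2}+\frac{\beta_s}{4q^2}\le1 .$$
It follows that $\mathbb E\exp\big(\frac q2\sum_{s>t}X_s-\sum_{s>t}\xi_s\beta_s\big)\le1$.

Within one epoch, Lemma 7 gives $\sum_s\xi_s\|W^\top u_s\|^2\le\operatorname{tr}(W^\top GW)\le2$, where $G$ is taken at the end of the epoch. Therefore $\sum_{s>t}\xi_s\beta_s\le2\sum_{j\ge0}4^{-j}<3$ always. Markov's inequality finishes the proof. ∎

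### 5.3 Proof of Proposition 6

**Property 1.** Each pass through Chase either answers a query or ends a round, so there are at most $Q+T$ passes. Using the stored vectors $M^\top f$ and near-linear-time integer arithmetic, a pass costs $\tilde O(qnL)$. The list operations and direct products involve only $O(\log d)$-bit numbers, and they cost $\tilde O(Td^2/q^2)$ in total.

Recall that $T=\Theta(dL)$ and $L\le n^{1-\delta}$. The remaining time, including that of $\mathcal A$, is
$$\tilde O\big(qn^{3-\delta}L+TqnL\big)=\tilde O\big(Tq^{13}d^{2-\delta}\big)=\tilde O(Td^2/q^2).$$

**Property 2.** Suppose that in rule (c) some entry $(i,j)$ of $Y-MZ$ exceeds $h_t/d^2$ in absolute value. Whatever the other coordinates of $f$ are, at least one choice of $f_i$ gives $|\ell(\tilde x)|>h_t/d^2$. The unused vectors are independent of the query, so the test misses with probability at most $2^{-q}$.

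Thus, except with probability $(Q+T)2^{-q}$, every accepted pair satisfies
$$\|Z_t-C_t\|_F\le h_t/8,\qquad \max_{i,j}|(Y_t-MZ_t)_{ij}|\le h_t/d^2 .$$
If $\xi_t=1$, then (7) is immediate. If $\xi_t=0$, we use
$$\|\theta_t\|=1,\qquad \|\theta_t\|_1=q^2,\qquad h_{t-1}\le2h_t,\qquad (C_t-C_{t-1})\theta_t=h_tu_t .$$
Before the final rounding, these give $\|\hat z_t-w_t\|\le3/8+d^{-3}$ and $\|\hat y_t-M\hat z_t\|_\infty\le3q^2/d^2$. Rounding adds at most $2d^{-2}$ to either bound. So (7) holds for large $d$.

**Property 3.** Define
$$x^*=(C_T,MC_T),\qquad K=x^*+[-r,r]^n .$$
We have $\|C_T\|_F\le\sum_{t\ge1}h_t\le d$, so every coordinate of $x^*$ is at most $d^{3/2}$ in absolute value. Hence $K\subseteq[-R,R]^n$, and $K$ contains a ball of radius $r$. It is independent of the coins of $\mathcal A$.

Call an answer $c$ to a query $x$ *strict* if $c^\top(x'-x)>0$ for all $x'\in K$. Answers of type (a) are strict. For the other types, note that for $x'\in K$,
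$$c^\top(x'-x)\ge c^\top(x^*-\tilde x)-2r\|c\|_1. \tag{8}$$

For type (c), we have $\ell(x^*)=0$ and $\|c\|_1\le2d^2$. The right side of (8) exceeds $h_t/d^2-4rd^2$, which is nonnegative by (6). So these answers are always strict.

For type (b), put $D=\|Z-C_t\|_F>h_t/8$ and $W=(Z-C_t)/D$. The right side of (8) is at least
$$D\big(D-\langle W,C_T-C_t\rangle-2r\sqrt n\big),$$
and $2r\sqrt n\le h_t/16$ by (6). The matrix $W$ is determined by the table, the coins of $\mathcal A$, and $(\xi_s,\theta_s)_{s\le t}$. So Lemma 8 applies. A union bound over rounds and query indices shows that all answers are strict, except with probability $QTe^{3-q/32}=o(1)$.

By a Chernoff bound, the list overflows in some epoch with probability at most $Ee^{-d/(3q^2)}=o(1)$.

Now fix the table and all $(\xi_s,\theta_s)$, which fixes $K$. Define a legal oracle for $K$ as follows. It copies the procedure as long as the procedure gives strict answers. From the first query for which this fails, it reports membership or returns a violated facet of $K$. Against this oracle, $\mathcal A$ queries a point of $K$ within its time bound with probability at least $2/3$.

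Suppose that this happens, that all the procedure's answers are strict, and that the list never overflows. Then the simulated run is an initial segment of this legal run. A query in $K$ has no strict answer, so if the procedure reaches that query, it accepts it by rule (d) in every remaining round. The procedure therefore completes all $T$ rounds. The three events hold together with probability at least $2/3-o(1)\ge1/2$. ∎

### 5.4 From the weak multiplier to OMv

**Amplification.** Run $\lceil\log_2^2d\rceil$ independent copies of the procedure on the same inputs. In each round, use the output of the first copy that has not quit. Call this a *multiplier*. It satisfies (7) in all $T$ rounds, except with probability $2^{-\Omega(\log^2d)}$.

**Refinement.** Take $J=2\log_2d$ independent multipliers, numbered from $0$. Given $v\in\{0,1\}^d$, put $w^{(0)}=v/d$. For $j=0,\dots,J-1$, give $w^{(j)}$ to multiplier $j$, receive $(\hat z^{(j)},\hat y^{(j)})$, and set
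$$w^{(j+1)}=2\big(w^{(j)}-\hat z^{(j)}\big).$$
By (7), this vector lies in $d^{-3}\mathbb Z^d$ and has norm at most $1$. If a multiplier has failed to produce such a vector, pass on $0$ instead.

The whole input sequence of multiplier $j$ depends only on the OMv input and on multipliers $0,\dots,j-1$. So the independence hypothesis of Proposition 6 holds.

When no multiplier fails, $w^{(0)}=\sum_{j<J}2^{-j}\hat z^{(j)}+2^{-J}w^{(J)}$. Therefore
$$\Big\|Mv-d\sum_{j<J}2^{-j}\hat y^{(j)}\Big\|_\infty\le\frac14+\frac1{\sqrt d}<\frac12 ,$$
and rounding recovers $Mv$ exactly. We thus obtain $T$ exact online products in time $\tilde O(Td^2/q^2)$, after $\tilde O(d^7)$ preprocessing.

**Blocks.** Given an OMv instance of size $N$, let $d$ be the largest power of two with $d^7\le N$. Split the matrix into $O(N^2/d^2)$ blocks of size $d\times d$, padding with zeros, and build the tables for each block once.

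Process the vectors in batches of $T\le N$. For each batch, restart the multipliers with the same tables. Each pair of a block and a batch fails with probability $2^{-\Omega(\log^2d)}$. There are only $d^{O(1)}$ such pairs, so by a union bound all of them succeed with probability $1-o(1)$. This step needs no independence between batches.

The total time, including preprocessing and adding up the block products, is
$$\tilde O\Big(\frac{N^2}{d^2}\Big(d^7+\frac{Nd^2}{q^2}\Big)\Big)=\tilde O(N^3/q^2)=\tilde O\big(N^{3-2\delta/105}\big)=O\big(N^{3-\delta/60}\big).$$
This proves Theorem 2. ∎

## 6. Scope of the results

The lower bound is conditional. By Theorem 3, an unconditional version would prove that integer OMv has no truly subcubic algorithm.

The upper and lower bounds on word-RAM time agree up to $n^{o(1)}$ when $\log\kappa=n^{o(1)}$. For larger $\kappa$ they differ by about a further factor $\log\kappa$, the cost of one arithmetic operation.

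Theorem 2 uses an oracle whose choice among valid answers depends on earlier queries. For deterministic algorithms this makes no difference, since answers to repeated queries can be cached. I have not proved the bound for bounded-error algorithms that are guaranteed to work only with memoryless oracles.
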